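\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\title{Heights, curvature and cones of Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Bbig}{\mathrm{Big}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Wr}{\mathrm{Wr}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
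\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety with trivial canonical bundle over a number field. We prove that the Faltings height of $X$ controls the full curvature tensor of its Ricci-flat metrics. On average over the conjugates of $X$, the logarithm of the curvature of a unit volume metric is at most linear in the height. The constant depends on the dimension and on the ratio of the Seshadri constant to the volume. It does not depend on the degree of the polarization. We deduce a compactness theorem for the movable cone modulo birational automorphisms. We also show that, in every dimension, the effective cone conjecture for a Calabi--Yau manifold is equivalent to a lower bound for Seshadri constants.
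\end{abstract}

\maketitle

\section{Introduction and overview of results}

The movable cone of a Calabi--Yau manifold $X$ is divided into the nef cones of its minimal models. Wilson \cite{Wilson} and Lutz \cite{LutzCone,LutzRefl} described how these cones change when a threefold is deformed, and found that the change is governed by reflection groups. Behind this work lies the cone conjecture of Morrison and Kawamata \cite{Morrison,Kawamata}, which predicts that the whole picture is finite modulo $\Bir(X)$.

By Yau's theorem, each ample class on each smooth minimal model carries a Ricci-flat metric. The conjecture therefore asks for a compactness property of these metrics. The difficulty is that the classes in question are proportional to line bundles of unbounded degree, so the boundedness theorems for polarized varieties do not apply. One needs a birational invariant of $X$ which controls the metric and ignores the degree. We show that the Faltings height is such an invariant.

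For an ample class $L$ on an $n$-dimensional variety, the \emph{Seshadri ratio} is
\[
\hat\varepsilon(L)=\frac{\varepsilon(L)}{(L^n)^{1/n}}\in(0,1],
\qquad\text{where}\quad \varepsilon(L)=\inf_x\varepsilon(L,x)
\]
is the global Seshadri constant. It depends only on the ray spanned by $L$. We write $h(X)$ for the birational form of the Faltings height given in Definition~\ref{def:height}. It is at most the normalized degree of the Hodge line of any semistable model, so every result below also holds for the usual Faltings height. For a place $v$ of a number field $K$ we put $n_v=[K_v:\QQ_v]/[K:\QQ]$.

\begin{theorem}[Height inequality]\label{thm:main}
Let $X$ be a smooth projective geometrically connected variety of dimension $n$ over a number field $K$, with $\omega_X\cong\cO_X$. Let $L$ be an ample line bundle with $\hat\varepsilon(L)\geq\epsilon$. For each archimedean place $v$, let $\omega_v$ be the Ricci-flat K\"ahler metric of volume one on $X_v(\CC)$ whose class is proportional to $c_1(L)$. Then
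\[
\sum_{v\mid\infty}n_v\Bigl(\log^+\|\Rm(\omega_v)\|_{\infty}+\log^+\frac1{\inj(\omega_v)}+\diam(\omega_v)^2\Bigr)
\leq C\bigl(1+\max\{h(X),0\}\bigr),
\]
where $C$ depends only on $n$ and $\epsilon$.
\end{theorem}

The main content is the bound on the curvature and the injectivity radius. No such bound holds one place at a time. Near a conifold degeneration the curvature tends to infinity, while the diameter and the archimedean term of the height stay bounded. The theorem says that the other places must then compensate.

From now on a \emph{Calabi--Yau manifold} is a smooth projective variety with $\omega_X\cong\cO_X$ and $H^2(X,\cO_X)=0$. The first consequence includes a uniform version of the Kodaira embedding theorem.

\begin{corollary}\label{cor:bounded}
Fix $n$, $\epsilon>0$ and $H\geq0$. Let $X$ be as in Theorem~\ref{thm:main}, with $h(X)\leq H$.
\begin{enumerate}
\item The sum of the Betti numbers of $X$ is at most $e^{C(1+H)}$, where $C=C(n,\epsilon)$.
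\item If $H^2(X,\cO_X)=0$, then $X_{\Qbar}$ has an ample line bundle whose degree is bounded in terms of $n$, $\epsilon$ and $H$. These manifolds therefore form finitely many deformation families.
\end{enumerate}
\end{corollary}

\subsection{The cone conjecture}
Now let $X$ be any complex Calabi--Yau manifold. A \emph{smooth minimal model} of $X$ is a Calabi--Yau manifold $X'$ together with a birational map to $X$. Such a map is an isomorphism in codimension one. It identifies $N^1(X',\ZZ)$ with $N^1(X,\ZZ)$ and preserves big classes and volumes.

We call an extreme point of the convex hull of $\Bbig(X)\cap N^1(X,\ZZ)$ a \emph{minimal class}. By the \emph{effective cone conjecture} we mean the statement that $\Bir(X)$ has a rational polyhedral fundamental domain on $\Bbig(X)^+$, the convex hull of the rational pseudoeffective classes. See \cite{GLSW} for its relation to the conjectures for the nef and movable cones.

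\begin{theorem}\label{thm:cone}
Let $X$ be a complex Calabi--Yau manifold of dimension $n$.
\begin{enumerate}
\item Fix $\epsilon>0$. Consider the classes $\alpha\in N^1(X,\RR)$ of volume one which are ample on some smooth minimal model and satisfy $\hat\varepsilon(\alpha)\geq\epsilon$ there. They lie in the $\Bir(X)$-translates of one compact subset of $\Bbig(X)$. The models which occur are finite in number up to isomorphism.
\item The effective cone conjecture holds for $X$ if and only if there is $\epsilon>0$ with the following property. For every minimal class $L$ there is an ample class $\beta$ on a smooth minimal model such that $L-\beta$ is pseudoeffective and
\[
\varepsilon(\beta)\geq\epsilon\max\{1,\vol(L)^{1/n}\}.
\]
\end{enumerate}
\end{theorem}

The condition in (2) does not mention automorphisms. We have not been able to verify it in general, so \emph{the cone conjecture itself is not proved here}. Our argument uses positivity at every point. It does not cover singular minimal models, or curves whose degree is very small compared with the volume.

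\subsection{Earlier work}
For principally polarized abelian varieties, the diameter term in Theorem~\ref{thm:main} is a form of Masser's matrix lemma \cite{Masser}; see also \cite{Autissier,GR}. The curvature term has no counterpart there. Within a fixed polarized family, non-collapsing is detected by Hodge theory \cite{Tosatti,Takayama}. Non-collapsed limits were studied in \cite{DS,LS}. The preprint \cite{NC} proves deformation finiteness for non-collapsed K\"ahler manifolds without a polarization. We use no structure theory of singular limits, since Theorem~\ref{thm:main} excludes them.

On the algebraic side, we rely on the finiteness theorems of Serebrennikov \cite{Ser}, which extend those of Szendr\H{o}i \cite{Szendroi} for threefolds. F.~Xu \cite{FXu} proves the cone conjecture for rationally connected klt pairs, assuming good minimal models. K.~Xu \cite{KXu} also works with real classes of volume one, in a study of Picard ranks and Hodge numbers. A preprint of Li \cite{Li}, which we know only from its title, concerns the cone conjecture in dimension three. Theorem~\ref{thm:cone} is thus mainly of interest in higher dimensions.

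\subsection{Proof overview}
Let $N$ be the dimension of the space of $j$-jets in $n$ variables. Since the canonical bundle is trivial, the Wronskian of $N$ sections of $L^k$ is a section of $L^{Nk}$. We take $j$ proportional to $k(L^n)^{1/n}$, which removes the degree of $L$ from all estimates. The Seshadri hypothesis ensures that the Wronskians have no common zero.

At a finite place, the Wronskian is bounded by the local term of the height. At an archimedean place we prove a sharper bound (Proposition~\ref{prop:wronskian}). The Wronskian is exponentially small at any point where geodesic balls have less than Euclidean volume over a long range of scales. The proof varies a Gaussian weight, in the spirit of the monotonicity formula of \cite{Poon}, and uses Berman's local holomorphic Morse inequality \cite{Berman}.

We then apply this bound three times to a basis of sections of smallest height. The method is related to the slope inequalities of Bost \cite{Bost} and to arithmetic ampleness \cite{Zhang}.
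\begin{itemize}
\item If the diameter were large, the Wronskians would generate a basis of still smaller height.
\item Inserting a power of one small section into half of the rows shows that the successive minima of $H^0(X,L^k)$ are close to each other.
\item If the curvature were large on a ball $B$, the Wronskians would stay small after giving $B$ a large weight. This weight changes the determinant of $H^0(X,L^k)$ by more than the second step allows.
\end{itemize}

\subsection{Outline}
Section~\ref{sec:background} collects facts on Seshadri constants, Ricci-flat metrics and heights. Section~\ref{sec:wronskian} contains the archimedean estimates. Section~\ref{sec:height} proves Theorem~\ref{thm:main}. Section~\ref{sec:cones} proves Corollary~\ref{cor:bounded} and Theorem~\ref{thm:cone}.

\section{Background}\label{sec:background}

In this section $X$ is smooth and projective of dimension $n$, and $\Omega$ is a nowhere vanishing $n$-form on $X$.

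\subsection{Background on jets}
Let $L$ be ample. We use two standard facts; see \cite[Section 5.1]{Laz}.
\begin{itemize}
\item If $k\varepsilon(L)>j+n$, then $L^k=\omega_X\otimes L^k$ generates $j$-jets at every point. Conversely, if $L^k$ generates $j$-jets at every point, then $\varepsilon(L)\geq j/k$.
\item Every nonzero $s\in H^0(X,L^k)$ and every point $x$ satisfy
\begin{equation}\label{eq:mult}
\mult_x s\leq k\,L^n/\varepsilon(L)^{n-1}.
\end{equation}
\end{itemize}
For the second, blow up $x$ and intersect the strict transform of $\operatorname{div}(s)$ with the $(n-1)$-st power of the nef class $L-\varepsilon(L)E$.

Put $N=\binom{n+j}{n}$ and $m=Nj/(n+1)$, so that $\sum_{|\beta|\leq j}|\beta|=nm$. The determinant of the bundle of $j$-jets of $L^k$ is $L^{Nk}\otimes\omega_X^m$. Write $s_i=f_i\,\mathbf e^k$ in a local frame $\mathbf e$ of $L$, and let $z$ be local coordinates. Then
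\begin{equation}\label{eq:wr}
\Wr(s_1,\dots,s_N)=\det\Bigl(\frac{\partial_z^\beta f_i}{\beta!}\Bigr)_{i,\ |\beta|\leq j}\cdot\Bigl(\frac{dz_1\wedge\dots\wedge dz_n}{\Omega}\Bigr)^m\mathbf e^{Nk}
\end{equation}
is a global section of $L^{Nk}$. It is nonzero at $x$ exactly when the $j$-jets of the $s_i$ at $x$ are linearly independent.

\subsection{Background on Ricci-flat metrics}\label{sec:metrics}
We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The Riemannian metric of a K\"ahler form $\omega$ is scaled so that $dd^c|z|^2$ gives the Euclidean metric, and volumes are computed with $\omega^n$. Thus a Euclidean ball of radius $r$ has volume $r^{2n}$, and $\tr_\omega dd^cf=\frac14\Delta f$. Other conventions only change the constants.

Let $\omega$ be Ricci-flat of volume one. For $y\in X$ and $0<s<1$, define $\varrho_y(s)$ and $e_y(s)$ by
\[
\vol B\bigl(y,\varrho_y(s)^{1/2}\bigr)=s^n,\qquad e_y(s)=\frac{\varrho_y(s)}{s}-1.
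\]
By the Bishop--Gromov theorem, $e_y$ is nonnegative and nondecreasing. For a fixed metric, $e_y(s)=O(s)$ as $s\to0$, uniformly in $y$.

Anderson's theorem \cite[Theorem 3.2]{Anderson} provides constants $\delta_n,C_n>0$ with the following property. If every ball of radius $r_0$ has volume at least $(1-\delta_n)r_0^{2n}$, then $|\Rm|\leq C_nr_0^{-2}$ and $\inj\geq r_0/C_n$. Set
\[
r(y)=\sup\{R\in(0,1]:\vol B(y,R)\geq(1-\delta_n)R^{2n}\}.
\]
Choose $x\in X$ with $r(x)\leq2\inf_yr(y)$, and put $r=r(x)$. We call $B=B(x,r)$ a \emph{critical ball} and $r$ its radius. After enlarging $C_n$, we have
\begin{equation}\label{eq:anderson}
\|\Rm\|_\infty\leq C_nr^{-2},\qquad\inj\geq r/C_n.
\end{equation}

\subsection{Background on heights}
Let $X$ be defined over a number field $K$. Absolute values are normalized so that $\sum_vn_v\log|c|_v=0$ for $c\in K^\times$. We want a height which is defined without semistable reduction and is visibly birational.

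\begin{definition}\label{def:height}
A \emph{chart} at a finite place $v$ consists of a transcendence basis $z$ of $K(X)$, an absolute value $|\cdot|_v$ on $K(X)$ extending the $v$-adic Gauss norm of $K(z)$, and a radius $t\in(0,1]$, such that
\begin{equation}\label{eq:chart}
|\partial_z^\beta f/\beta!|_v\leq t^{-|\beta|}|f|_v\qquad\text{for all }f\in K(X)\text{ and all }\beta.
\end{equation}
We then put $\|\Omega\|_v=t^n\,|\Omega/dz_1\wedge\dots\wedge dz_n|_v$. For example, a generically smooth component of the fibre of a model over $\cO_K$ gives a chart, with $z$ \'etale coordinates and $t=1$.

A \emph{gauge} $\cG$ is a choice of chart at every finite place, such that almost all the charts come from one projective model. At an archimedean place we put
\[
\|\Omega\|_v^2=\frac{n!}{(2\pi)^n}\Bigl|\int_{X_v(\CC)}\Omega\wedge\bar\Omega\Bigr|.
\]
Set $h(X,\cG)=-\sum_vn_v\log\|\Omega\|_v$. Let $h(X)$ be the infimum of $h(X,\cG)$ over all gauges over all finite extensions of $K$.
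\end{definition}

With this normalization, $\|\Omega\|_v$ is the pointwise norm of $\Omega$ for every Ricci-flat K\"ahler metric of volume one. The definition depends only on the function field, so $h$ is a birational invariant.

Suppose $\cX$ is a semistable model. At each $v$, a local generator of $H^0(\cX,\omega_{\cX/\cO_K})$ is nonzero on some component of the fibre. Taking these components as charts shows that $h(X)$ is at most the Faltings height $\widehat{\deg}\,H^0(\cX,\omega_{\cX/\cO_K})/[K:\QQ]$.

\begin{lemma}\label{lem:chart}
Let $|\cdot|_v$ extend the Gauss norm of $K(z)$ to $K(X)=K(z,y)$, and let $t\leq1$. If the Taylor series $\sum_\beta(\partial_z^\beta y/\beta!)w^\beta$ converges for $|w|<t$, then \eqref{eq:chart} holds. In particular gauges exist, and a gauge extends to any finite extension of $K$ without changing its height.
\end{lemma}

\begin{proof}
For $0\leq t'<t$, the function $f\mapsto\max_\beta t'^{|\beta|}|\partial_z^\beta f/\beta!|_v$ is a multiplicative norm on $K[z,y]$. It restricts to the Gauss norm on $K[z]$, and it depends continuously on $t'$. The Gauss norm has only finitely many extensions, so this norm is independent of $t'$. This proves \eqref{eq:chart} on $K[z,y]$. Inverting Taylor series gives it on the fraction field.

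Hensel's lemma gives convergence for some $t>0$, so charts exist. The convergence hypothesis is preserved by extension of the constants.
\end{proof}

The next lemma allows us to pass from number fields to $\CC$.

\begin{lemma}\label{lem:dense}
Let $\cX\to S$ be a smooth projective family of varieties with trivial canonical bundle over an integral $\Qbar$-variety. Then $h(\cX_s)$ is bounded above on a Zariski dense subset of $S(\Qbar)$.
\end{lemma}

\begin{proof}
After shrinking $S$, we may assume that $S$ is affine and that $\omega_{\cX/S}$ has a generator $\Omega$. We may also assume that the fibres are birational to the hypersurfaces $F(z,y)=0$, where $F\in\cO(S)[z,y]$ is monic in $y$. Write $\Omega=f\,dz_1\wedge\dots\wedge dz_n$.

Each of $y$, $1/F_y$ and $1/f$ satisfies an equation $P_0T^d+\dots+P_d=0$ with $P_i\in\cO(S)[z]$. Shrinking again, we may assume that some coefficient of each $P_0$ is a unit on $S$.

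Fix affine coordinates $s_i$ on $S$, and put $H_v(s)=\log\max\{1,|s_i|_v\}$. The points at which $\sum_vn_vH_v(s)$ is below a suitable constant are Zariski dense. Indeed, one may take the preimages of tuples of roots of unity under a Noether normalization.

Let $v$ be a finite place of a field of definition of $s$, and choose any extension of the Gauss norm. The equations above bound $\log|y|_v$, $-\log|F_y|_v$ and $-\log|f|_v$ from above by $CH_v(s)+c_v$. Here $c_v$ depends only on the residue characteristic and vanishes for almost all primes. By Hensel's lemma and Lemma~\ref{lem:chart}, we obtain a chart with $\log(1/t)$ bounded in the same way. Hence
\[
-\log\|\Omega_s\|_v\leq C'(H_v(s)+c_v).
\]
For almost all $v$ this is the chart of a fixed model of $\cX_s$.

Let $v$ be archimedean. On the unit polydisc, every branch of $f$ satisfies $|f|\geq|P_0|e^{-C(H_v(s)+1)}$. The mean of $\log|P_0|$ over the polydisc is at least $-C(H_v(s)+1)$, because one coefficient of $P_0$ is a unit. Jensen's inequality gives $-\log\|\Omega_s\|_v\leq C'(H_v(s)+1)$. Summing over all places proves the lemma.
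\end{proof}

\section{Wronskians and volumes of balls}\label{sec:wronskian}

Throughout this section $X$ is a complex manifold and $L$ is ample. We put $\lambda=(L^n)^{1/n}$ and give $L$ a Hermitian metric with curvature $\lambda\omega$, where $\omega$ is Ricci-flat of volume one. We scale $\Omega$ to have pointwise norm one. Fix $0<\tau\leq\frac12$, and for $k\geq1$ put
\[
q=k\lambda,\qquad j=\lfloor\tau q\rfloor,\qquad N=\binom{n+j}{n}\sim\frac{(\tau q)^n}{n!},\qquad \kappa_0=\frac\tau2\log\frac{en}{\tau}.
\]
Locally a section of $L^k$ has norm $\|s\|^2=|f|^2e^{-q\varphi}$, where $dd^c\varphi=\omega$. We write $\|s\|_\infty$ for the supremum norm.

The symbol $o(1)$ refers to $k\to\infty$ with $(X,L)$ fixed. It is uniform in the sections and points involved, but not in $(X,L)$. The constants $c,C>0$, with or without subscripts, depend only on $n$ and $\tau$.

For $y\in X$ and $0<u\leq1$, let $d_y$ be the distance from $y$, and consider the Hermitian form
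\[
Q_{y,u}(s)=\int_X\|s\|^2e^{-q(1/u-1)d_y^2}\,\omega^n.
\]
The form $Q=Q_{y,1}$ is the usual $L^2$ form.

\begin{proposition}[Wronskian inequality]\label{prop:wronskian}
Fix $u\in(0,1]$. Let $s_1,\dots,s_N\in H^0(X,L^k)$ be linearly independent, and let $G(u)$ be the logarithm of their Gram determinant for $Q_{y,u}$. Then
\[
\frac1{Nq}\log\|\Wr(s_1,\dots,s_N)(y)\|\leq\frac{G(u)}{2Nq}+\kappa_0+\frac\tau2\log\frac1u-\frac\tau8\int_0^{\tau u/2}e_y(s)\frac{ds}s+o(1).
\]
\end{proposition}

\begin{proof}
Fix $\eta>0$, and let $u_0\in(0,u)$ be small.

\smallskip\noindent\emph{Step 1: A bound for the density.}
Let $w\in[u_0,1]$. Take a $Q_{y,w}$-orthonormal basis $(\sigma_i)$ of the span of the $s_i$, and put $\rho_w=\sum\|\sigma_i\|^2e^{-q(1/w-1)d_y^2}$. We claim that
\begin{equation}\label{eq:density}
\rho_w\leq(1+o(1))\frac{q^n}{n!\,w^n},
\end{equation}
uniformly in $w$.

At any point $y'$, the function $d_y^2$ has a smooth upper support function with Laplacian at most $4n+\eta'$, for any given $\eta'>0$. Near $y$ we take $d_y^2$ itself. Elsewhere we use Calabi's function $(\delta+d_{y''})^2$, where $y''$ lies at a small distance $\delta$ from $y$ on a minimal geodesic to $y'$. The Laplacian bound is the Laplacian comparison theorem. The pairs $(y'',y')$ form a compact set which avoids the cut locus, so these functions are uniformly smooth near $y'$.

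It follows that the weight $\varphi+(1/w-1)d_y^2$ has a smooth upper support function $\psi$ at $y'$ with $\tr_\omega dd^c\psi(y')\leq n/w+\eta'/u_0$. Remove the pluriharmonic part of the $2$-jet of $\psi$ and apply the sub-mean value inequality, as in \cite{Berman}. This gives
\[
|f(y')|^2e^{-q\psi(y')}\leq\frac{q^n}{n!}\bigl(D+o(1)\bigr)\int|f|^2e^{-q\psi}\omega^n,
\]
with the integral taken over a small neighbourhood of $y'$. Here $D$ is the product of the eigenvalues of $dd^c\psi(y')$ if they are all positive, and $D=0$ otherwise. By the inequality of arithmetic and geometric means, $D\leq(1/w+\eta'/u_0)^n$. The value $\rho_w(y')$ is the maximum of the weighted pointwise norm squared over sections with $Q_{y,w}=1$. Since $\eta'$ was arbitrary, \eqref{eq:density} follows.

\smallskip\noindent\emph{Step 2: Monotonicity.}
Differentiating the determinant gives
\[
G'(w)=\frac q{w^2}\int_Xd_y^2\,\rho_w\,\omega^n,\qquad\int_X\rho_w\,\omega^n=N.
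\]
Under the constraint \eqref{eq:density}, the first integral is smallest when the mass fills a ball centred at $y$. That ball has volume $(1+o(1))(\tau w)^n$. The mean of $d_y^2$ over the ball of volume $s^n$ is
\[
n\int_0^1\varrho_y(s\xi)\xi^{n-1}d\xi=\frac{ns}{n+1}+ns\int_0^1e_y(s\xi)\xi^nd\xi\geq\frac{ns}{n+1}+\frac s4e_y(s/2).
\]
Integrating from $u_0$ to $u$, we obtain
\begin{equation}\label{eq:monotone}
\frac{G(u)-G(u_0)}{Nq}\geq\frac{n\tau}{n+1}\log\frac u{u_0}+\frac\tau4\int_{\tau u_0/2}^{\tau u/2}e_y(s)\frac{ds}s-o(1).
\end{equation}

\smallskip\noindent\emph{Step 3: Small scales.}
Choose coordinates and a frame at $y$ with $\varphi=|z|^2+O(|z|^3)$. On a ball $|z|\leq R$, with $R$ depending on $\eta$ but not on $y$ or $u_0$, we have
\[
q\bigl(\varphi+(1/u_0-1)d_y^2\bigr)\leq P|z|^2,\qquad P=(1+\eta)q/u_0.
\]
Take $u_0$ so small that $PR^2\geq2(j+n)$ for large $k$. The monomials are orthogonal on this ball for the weight $e^{-P|z|^2}$. By Markov's inequality, $z^\beta$ has squared norm at least $\frac12\pi^n\beta!\,P^{-|\beta|-n}$ when $|\beta|\leq j$. Comparing Gram determinants gives
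\[
\log\|\Wr(y)\|^2\leq G(u_0)+\sum_{|\beta|\leq j}\log\frac{P^{|\beta|}}{\beta!}+O(N\log q).
\]
For $|\beta|\leq j$ we have $q^{|\beta|}/\beta!\leq(nq)^{|\beta|}/|\beta|!\leq(enq/j)^j$. Also $\sum|\beta|=nNj/(n+1)$. Therefore
\[
\frac1{Nq}\log\|\Wr(y)\|^2\leq\frac{G(u_0)}{Nq}+2\kappa_0+\frac{n\tau}{n+1}\log\frac{1+\eta}{u_0}+o(1).
\]
Combine this with \eqref{eq:monotone}. The terms in $\log u_0$ cancel. We conclude by letting $\eta$ and $u_0$ tend to zero.
\end{proof}

Put $J(y)=\int_0^{\tau/2}e_y(s)\,ds/s\geq0$. Taking $u=1$ and using Hadamard's inequality, we find that
\begin{equation}\label{eq:basic}
\frac1{Nq}\log\|\Wr(s_1,\dots,s_N)(y)\|\leq\kappa_0-\frac\tau8J(y)+o(1)\qquad\text{if all }\|s_i\|_\infty\leq1.
\end{equation}

\begin{lemma}\label{lem:deficit}
Let $B=B(x,r)$ be a critical ball.
\begin{enumerate}
\item For all $y\in X$, we have $J(y)\geq c\diam(\omega)^2-C$.
\item For all $y\in B$, we have $J(y)\geq c\log(1/r)-C$.
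\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $D=\diam(\omega)$, and choose $y'$ at distance $d\geq D/2$ from $y$. For $R<d$, the ball $B(y,R)$ lies in the annulus of radii $d\pm R$ around $y'$. By Bishop--Gromov, this annulus has volume at most $1-\bigl(\frac{d-R}{d+R}\bigr)^{2n}$. Hence $\vol B(y,R)\leq8nR/D$, which also holds trivially for $R\geq d$. It follows that $e_y(s)\geq D^2s^{2n-1}/(8n)^2-1$. Now integrate over $[\tau/4,\tau/2]$.

(2) We may assume $r<1$. For $R\geq C_1r$, with $C_1$ large, we have
\[
\vol B(y,R)\leq\vol B(x,R+r)\leq(1-\delta_n)(R+r)^{2n}\leq(1-\delta_n/2)R^{2n}.
\]
Since $\varrho_y(s)\geq s$, this gives $e_y(s)\geq(1-\delta_n/2)^{-1/n}-1$ for all $s\geq C_1^2r^2$. The claim follows by integrating.
\end{proof}

So Wronskians are small on a critical ball. To exploit this we need many sections which are \emph{not} small there. For a nonzero section $s$, put $\Phi_s=\log(\|s\|_\infty/\|s\|)\geq0$.

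\begin{lemma}\label{lem:harnack}
Let $s\in H^0(X,L^k)$ be nonzero, let $R>0$, and let $y\in B(x,2R)$. Then the mean of $\Phi_s$ over $B(x,R)$ is at most $C_2(\Phi_s(y)+qR^2)$.
\end{lemma}

\begin{proof}
We have $\Delta\Phi_s\leq2nq$ in the sense of distributions. If $p_t$ is the heat kernel, this gives $\int p_t(y,\cdot)\Phi_s\leq\Phi_s(y)+2nqt$. By the Li--Yau estimate \cite{LY} and volume doubling, $p_{R^2}(y,\cdot)\geq c/\vol B(x,R)$ on $B(x,R)$. Since $\Phi_s\geq0$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:bubble}
There is an integer $p\geq2$, depending only on $n$ and $\tau$, with the following property. Let $B=B(x,r)$ be a critical ball. Then every sequence $k\to\infty$ has a subsequence along which, for some fixed $A\geq0$, the following hold.
\begin{enumerate}
\item If $s_1,\dots,s_N\in H^0(X,L^k)$ satisfy $\|s_i\|_\infty\leq1$, then
\[
\frac1{Nq}\log\sup_B\|\Wr(s_1,\dots,s_N)\|\leq\kappa_0-A+o(1).
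\]
\item There is a subspace $U_k\subset H^0(X,L^{pk})$ of dimension at least $N/2$ whose nonzero elements satisfy
\[
A+\frac1{pq}\log\frac{\sup_B\|s\|}{\|s\|_\infty}\geq c\log\frac1r-C-o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\ell=\log(1/r)\geq0$ and $Q'(s)=\int_{B(x,2r)}\|s\|^2\omega^n$. Let $1\geq\mu_1\geq\mu_2\geq\cdots$ be the eigenvalues of $Q'$ with respect to $Q$, and write
\[
\mu_{\lceil N/2\rceil}=e^{-2q\theta_k}.
\]
Lemma~\ref{lem:harnack} with $R>\diam(\omega)$ gives $\int_X\Phi_s\,\omega^n=O(q)$. By Jensen's inequality the sequence $\theta_k$ is bounded, with a bound depending on $(X,L)$. Pass to a subsequence with $\theta_k\to\theta\geq0$.

We have no uniform bound on $\theta$. The point is that a large $\theta$ improves the estimate for the Wronskians.

\smallskip\noindent\emph{Step 1: Choice of $A$.}
Let $y\in B$ and $\|s_i\|_\infty\leq1$. We may assume that the $s_i$ are independent. Put $W=\frac1{Nq}\log\|\Wr(s_1,\dots,s_N)(y)\|$. By \eqref{eq:basic} and Lemma~\ref{lem:deficit},
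\begin{equation}\label{eq:first}
W\leq\kappa_0-c_3\ell+C_3+o(1).
\end{equation}

Define $u$ by $1/u=1+2\theta/r^2$. Outside $B(x,2r)$ we have $d_y\geq r$, so $Q_{y,u}\leq Q'+e^{-2q\theta}Q$. The min-max principle and Hadamard's inequality give
\[
G(u)\leq\sum_{i\leq N}\log(\mu_i+e^{-2q\theta})\leq-Nq(\theta-o(1)).
\]
Now apply Proposition~\ref{prop:wronskian}. Since $\tau\leq\frac12$ and $\log(1/u)\leq\theta+1+2\ell$, we get
\begin{equation}\label{eq:second}
W\leq\kappa_0-\frac\theta4+\frac\ell2+1+o(1).
\end{equation}

Average \eqref{eq:first} and \eqref{eq:second} with weights $1/(1+c_3)$ and $c_3/(1+c_3)$. The result is $W\leq\kappa_0-c_4(\theta+\ell)+C_4+o(1)$. We also have $W\leq\kappa_0+o(1)$ by \eqref{eq:basic}. So (1) holds with
\[
A=\max\{0,\ c_4(\theta+\ell)-C_4\}.
\]

\smallskip\noindent\emph{Step 2: Choice of $U_k$.}
Fix an integer $p\geq\max\{2,C_2/c_4\}$. Recall that the Bergman function of $L^k$ is $(1+o(1))q^n/n!$ \cite{Tian,Zelditch}. This has two consequences. First, $\|s\|_\infty^2\leq O(q^n)Q(s)$ for all $s$. Second, the reproducing kernel at $x$ is a section $\sigma\in H^0(X,L^{(p-1)k})$ with $\Phi_\sigma(x)=o(1)$.

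Let $V_k$ be the span of the first $\lceil N/2\rceil$ eigenvectors of $Q'$, and put $U_k=\sigma\cdot V_k$. For nonzero $s\in V_k$ we have $Q'(s)\geq e^{-2q\theta_k}Q(s)$. Hence $\Phi_s\leq(\theta+o(1))q$ at some point of $B(x,2r)$.

Apply Lemma~\ref{lem:harnack} to $s$ and to $\sigma$ with $R=r\leq1$, and use $\Phi_{\sigma s}\leq\Phi_\sigma+\Phi_s$. This gives
\[
\inf_B\Phi_{\sigma s}\leq C_2(\theta+p+o(1))q.
\]
The left-hand side of (2) is therefore at least $A-C_2\theta/p-C_2-o(1)$. By the choice of $p$, this is at least $c_4\ell-C_4-C_2-o(1)$.
\end{proof}

\section{The height inequality}\label{sec:height}

Let $X$, $L$ and $\epsilon$ be as in Theorem~\ref{thm:main}. The left-hand side of the theorem is unchanged by finite extensions of $K$. We may therefore assume that $K$ is totally imaginary. It is enough to prove the inequality with $h(X)$ replaced by $h(X,\cG)$, for an arbitrary gauge $\cG$ over $K$.

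We keep the notation of Section~\ref{sec:wronskian}, with $\tau=\epsilon/2$, and put
\[
\kappa=\kappa_0+\frac\tau{n+1}\max\{h(X,\cG),0\}.
\]

\subsection{Heights of sections}
Let $R_k=H^0(X,L^k)$, and fix a nonzero rational section $\mathbf e$ of $L$. At a finite place put $\|s\|_v=|s/\mathbf e^k|_v$, using the chart of $\cG$. At an archimedean place let $\|s\|_v$ be the supremum norm for a metric on $L$ with curvature $\lambda\omega_v$. For nonzero $s\in R_k$ define
\[
H(s)=\sum_vn_v\log\|s\|_v.
\]
Then $H(ss')\leq H(s)+H(s')$. Define
\[
a=\inf_k\ \inf_{0\neq s\in R_k}\frac{H(s)}{k\lambda},\qquad
b=\limsup_{k\to\infty}\ \inf_{\text{bases }(s_i)\text{ of }R_k}\ \max_i\frac{H(s_i)}{k\lambda}.
\]

\begin{lemma}\label{lem:minima}
\leavevmode
\begin{enumerate}
\item If $t_1,\dots,t_d\in R_l$ are nonzero and have no common zero, then $b\leq\max_iH(t_i)/(l\lambda)$.
\item We have $-\infty<a\leq b<\infty$.
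\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $L$ is ample, $\bigoplus R_k$ is a finite module over $K[t_1,\dots,t_d]$. So $R_k$ is spanned by products of an element of a fixed finite set with a monomial of degree $k/l+O(1)$ in the $t_i$. Subadditivity of $H$ gives the claim. In particular $b<\infty$.

(2) The absolute values in $\cG$ are divisorial. Choose a normal projective model of $(X,L)$ on which each of them belongs to a component of a fibre. For almost all $v$, the norm $\|\cdot\|_v$ is the norm given by this model.

At the remaining finite places, the two norms on $R_k$ differ by a factor $e^{O(k)}$. This is Izumi's inequality \cite{Rees}: the normalized orders of a section of $L^k$ along the components of one fibre differ by $O(k)$.

For the model norms we have $H(s)\geq-O(k)$. Indeed, one intersects the arithmetic divisor of $s$ with the $n$-th power of an arithmetically ample line bundle.
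\end{proof}

At a finite place, \eqref{eq:wr} and \eqref{eq:chart} give
\[
\|\Wr(s_1,\dots,s_N)\|_v\leq\|\Omega\|_v^{-m}\prod_i\|s_i\|_v.
\]
At an archimedean place, we may apply Section~\ref{sec:wronskian} to $\Omega/\|\Omega\|_v$, which produces the same factor $\|\Omega\|_v^{-m}$. Note that $m/(Nq)\to\tau/(n+1)$. Summing over all places and using \eqref{eq:basic}, we see that every nonzero Wronskian satisfies
\begin{equation}\label{eq:global}
\frac{H(\Wr(s_1,\dots,s_N))}{Nq}\leq\frac1N\sum_i\frac{H(s_i)}q+\kappa-\frac\tau8\sum_{v\mid\infty}n_v\inf_yJ_v(y)+o(1).
\end{equation}

For each $k$, fix a basis $\mathcal B_k$ of $R_k$ whose elements have height at most $(b+o(1))q$. For large $k$, the bundle $L^{k'}$ generates $j$-jets at every point whenever $k'\geq3k/4$. In particular, the Wronskians of $N$-tuples from $\mathcal B_k$ have no common zero.

\subsection{Proof of Theorem~\ref{thm:main}}
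\leavevmode

\smallskip\noindent\emph{Step 1: The diameter.}
Apply Lemma~\ref{lem:minima}(1) and \eqref{eq:global} to the Wronskians of $\mathcal B_k$. We obtain
\[
b\leq b+\kappa-\frac\tau8\sum_{v\mid\infty}n_v\inf_yJ_v(y).
\]
Since $b$ is finite, Lemma~\ref{lem:deficit}(1) gives
\begin{equation}\label{eq:diam}
\sum_{v\mid\infty}n_v\diam(\omega_v)^2\leq C(1+\kappa).
\end{equation}

\smallskip\noindent\emph{Step 2: The minima are close together.}
Put $\delta=\tau\epsilon^{n-1}/(4n)$. We claim that
\begin{equation}\label{eq:flat}
b-a\leq2\kappa/\delta.
\end{equation}
Take a nonzero $s\in R_l$, and put $a_s=H(s)/(l\lambda)$ and $i=\lfloor\delta k/l\rfloor$. The elements of $s^i\mathcal B_{k-il}\subset R_k$ have height at most $(b-\delta(b-a_s)+o(1))q$.

Let $y$ be a geometric point of $X$. By \eqref{eq:mult}, the multiplicity $\mu$ of $s^i$ at $y$ is at most $\delta q/\epsilon^{n-1}=\tau q/(4n)$. The $j$-jets of $s^i\mathcal B_{k-il}$ span the ideal generated by $s^i$ in $\cO_y/\mathfrak m_y^{j+1}$. For large $k$ this ideal has dimension
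\[
\binom{n+j-\mu}n\geq N\Bigl(1-\frac\mu j\Bigr)^n\geq\lceil N/2\rceil.
\]
So we may choose $\lceil N/2\rceil$ elements of $s^i\mathcal B_{k-il}$ with independent jets at $y$. We complete their jets to a basis using elements of $\mathcal B_k$.

The Wronskians of all tuples of this mixed form therefore have no common zero. Lemma~\ref{lem:minima}(1) and \eqref{eq:global} give
\[
b\leq b-\frac\delta2(b-a_s)+\kappa.
\]
Taking the infimum over $s$ proves \eqref{eq:flat}.

\smallskip\noindent\emph{Step 3: Weighted norms.}
For each archimedean $v$, choose a critical ball $B_v$ of radius $r_v$. Apply Proposition~\ref{prop:bubble} at each of these places in turn. We obtain numbers $A_v\geq0$ and one sequence of integers $k$ which works for all of them. For $s\in R_l$, define
\[
\|s\|'_v=\max\Bigl\{\|s\|_v,\ e^{l\lambda A_v}\sup_{B_v}\|s\|\Bigr\}.
\]
Leave the norms at the finite places unchanged, and define $H'$ and $b'$ as before. The new norms are submultiplicative, so Lemma~\ref{lem:minima}(1) holds for them.

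By \eqref{eq:basic} and Proposition~\ref{prop:bubble}(1), the nonzero Wronskians of $\mathcal B_k$ satisfy $H'\leq Nq(b+\kappa+o(1))$ along our sequence. Hence
\begin{equation}\label{eq:bprime}
b'\leq b+\kappa.
\end{equation}

\smallskip\noindent\emph{Step 4: Comparison of determinants.}
Put $E=R_{pk}$ and $d=\dim E\sim(pq)^n/n!$. By John's theorem we may replace each archimedean norm on $E$ by a Hermitian norm, at the cost of a factor $\sqrt{2d}$. Let $H(\det E)$ and $H'(\det E)$ be the resulting heights of a generator of $\det E$. They have the same terms at the finite places.

The adelic form of Minkowski's theorem \cite{BV} gives a nonzero $s\in E$ with $H(s)\leq H(\det E)/d+O(\log d)$. Hadamard's inequality bounds $H'(\det E)$ by the sum of the heights of any basis, up to $O(d\log d)$. Thus
\begin{equation}\label{eq:dets}
\frac{H(\det E)}{dpq}\geq a-o(1),\qquad\frac{H'(\det E)}{dpq}\leq b'+o(1).
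\end{equation}

On the other hand, $\|\cdot\|'_v\geq\|\cdot\|_v$ on all of $E\otimes_v\CC$. By Proposition~\ref{prop:bubble}(2), there is a subspace of dimension at least $N/2$ on which
\[
\log\frac{\|s\|'_v}{\|s\|_v}\geq pq\Bigl(c\log\frac1{r_v}-C-o(1)\Bigr).
\]
Since $N/d\to(\tau/p)^n$, the min-max principle gives
\[
\frac{H'(\det E)-H(\det E)}{dpq}\geq\frac12\Bigl(\frac\tau p\Bigr)^n\sum_{v\mid\infty}n_v\Bigl(c\log\frac1{r_v}-C\Bigr)-o(1).
\]
By \eqref{eq:flat}, \eqref{eq:bprime} and \eqref{eq:dets}, the left-hand side is at most $\kappa+2\kappa/\delta+o(1)$. Letting $k\to\infty$, we conclude that
\[
\sum_{v\mid\infty}n_v\log\frac1{r_v}\leq C(1+\kappa).
\]
Together with \eqref{eq:anderson} and \eqref{eq:diam}, this proves the theorem. \qed

\section{Boundedness and cones}\label{sec:cones}

\subsection{Integral classes near a real class}
Since $\sum_{v\mid\infty}n_v=1$, the bound of Theorem~\ref{thm:main} holds at one archimedean place at least. We use this place to produce line bundles.

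\begin{proposition}\label{prop:kodaira}
Fix $n$, $\epsilon$ and $H$. There is a constant $M$ with the following property. Let $X$ be an $n$-dimensional Calabi--Yau manifold over $\Qbar$ with $h(X)\leq H$. Let $L$ be ample with $\hat\varepsilon(L)\geq\epsilon$, and put $\alpha=L/(L^n)^{1/n}$. Then there is $D\in N^1(X,\ZZ)$ such that $D-\alpha$ and $M\alpha-D$ are ample.
\end{proposition}

\begin{proof}
Choose a place $v$ as above. The metric $\omega_v$ is Ricci-flat, with bounded curvature and diameter and with volume one. By the Cheeger--Gromov theorem and elliptic regularity, such metrics form a precompact set in the $C^\infty$ topology, modulo diffeomorphisms.

It follows that $H^2(X_v,\ZZ)/\mathrm{torsion}$ has a basis of bounded size whose harmonic representatives $\eta_i$ have bounded supremum norm. Since $H^2(X,\cO_X)=0$, the $\eta_i$ have type $(1,1)$ and their classes are algebraic.

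Write $M_1\alpha$ in this basis, and round its coordinates to integers. The resulting class $D$ is represented by $M_1\omega_v+\sum t_i\eta_i$ with $|t_i|\leq\frac12$. If $M_1$ is large in terms of the bounds above, this form lies strictly between $\omega_v$ and $2M_1\omega_v$. Ampleness does not depend on the embedding of $\Qbar$ in $\CC$, so we may take $M=2M_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bounded}]
At some place we have $|\Rm|\leq r^{-2}$ and $\inj\geq r$, where $r=e^{-C(1+H)}$. The manifold is then covered by $O_n(r^{-2n})$ convex balls, each meeting $O_n(1)$ others. The nerve of this cover gives (1), since Betti numbers do not depend on the place.

For (2), the class $D$ of Proposition~\ref{prop:kodaira} is ample with $D^n\leq M^n$. Since $\omega_X$ is trivial, a multiple of $D$ depending only on $n$ is very ample \cite{Demailly}. This gives boundedness.
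\end{proof}

The birational invariance of the height now gives a bound which is uniform over all smooth minimal models.

\begin{proposition}\label{prop:complex}
Let $X$ be a complex Calabi--Yau manifold and let $\epsilon>0$. There is $M=M(X,\epsilon)$ with the following property. If $L$ is an ample line bundle on a smooth minimal model $X'$, with $\hat\varepsilon(L)\geq\epsilon$ and $\alpha=L/(L^n)^{1/n}$, then $D-\alpha$ and $M\alpha-D$ are ample on $X'$ for some $D\in N^1(X',\ZZ)$.
\end{proposition}

\begin{proof}
Spread $X$ out to a family $\cX\to S$ over $\Qbar$, with $\Qbar(S)\subset\CC$. By Lemma~\ref{lem:dense}, there are a constant $H$ and a dense set $\Sigma\subset S(\Qbar)$ on which $h(\cX_s)\leq H$. Both are chosen independently of $X'$ and $L$.

Next spread out $X'$, the birational map, $L$, and a basis of $N^1(X',\ZZ)$, over an integral variety $S'$ dominating $S$. Generation of jets is an open condition. After shrinking $S'$, each fibre is therefore a Calabi--Yau manifold which is birational to the corresponding fibre of $\cX$ and on which $\hat\varepsilon(L)\geq\epsilon/2$. The chosen basis generates $H^2(X',\ZZ)$ modulo torsion. By parallel transport it is a basis of $N^1$ on every fibre.

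The image of $S'$ contains an open subset of $S$, so some $s'\in S'(\Qbar)$ lies over $\Sigma$. The fibre at $s'$ has height at most $H$. Apply Proposition~\ref{prop:kodaira} to this fibre. The two resulting classes are ample at $s'$, hence at the generic point of $S'$, and hence on $X'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cone}}
We use the following results of Serebrennikov \cite[Introduction]{Ser}, which hold for smooth complex projective varieties with torsion canonical bundle.
\begin{itemize}
\item In a fixed birational class, those which carry a very ample line bundle of bounded degree are finite in number up to isomorphism.
\item On each of them, the integral ample classes of a given degree form finitely many orbits under the automorphism group.
\end{itemize}
We also use a criterion of Looijenga \cite[Proposition-Definition 4.1 and Application 4.14]{Looijenga}. Let a group act on a lattice $\Lambda$ and preserve an open nondegenerate convex cone $\mathcal C$. It has a rational polyhedral fundamental domain on $\mathcal C^+$ if and only if it has finitely many orbits on the extreme points of the convex hull of $\mathcal C\cap\Lambda$. Thus the effective cone conjecture says that the minimal classes are finite modulo $\Bir(X)$.

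\smallskip\noindent\emph{Part (1).}
The function $\hat\varepsilon$ is continuous on the ample cone. Approximating $\alpha$ by a rational class, we deduce from Proposition~\ref{prop:complex} that there is an integral class $D$ on the model $X'$ such that $D-\alpha$ and $M\alpha-D$ are nef. Here $M$ depends only on $X$ and $\epsilon$.

The class $D$ is ample, $D^n\leq M^n$, and a bounded multiple of $D$ is very ample. By Serebrennikov's theorems, there are finitely many pairs $(X',D)$ up to isomorphism. An isomorphism between two smooth minimal models is an element of $\Bir(X)$. So, modulo $\Bir(X)$, the class $\alpha$ lies in one of finitely many sets
\[
\{\gamma:\ D-\gamma\text{ and }M\gamma-D\text{ are nef on }X'\}.
\]
Each of them is a compact subset of $\Bbig(X)$.

\smallskip\noindent\emph{Part (2).}
Suppose first that the conjecture holds. The condition on $L$ is invariant under $\Bir(X)$, so only finitely many minimal classes need to be considered. For each of them we take $\beta$ to be a small ample class on $X$, and we then choose $\epsilon$ small.

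Conversely, suppose that the condition holds. Let $L$ be a minimal class, and let $\beta$ be as in the statement. Since $\vol(\beta)\leq\vol(L)$, we have $\hat\varepsilon(\beta)\geq\epsilon$. We also have $\vol(\beta)^{1/n}\geq\varepsilon(\beta)\geq\epsilon$.

By (1), after applying an element of $\Bir(X)$, the class $\beta/\vol(\beta)^{1/n}$ lies in a fixed compact subset of $\Bbig(X)$. Hence there is a fixed open ball $U$ around the origin of $N^1(X,\RR)$ with $\beta+U\subset\Bbig(X)$. It follows that $L+U\subset\Bbig(X)$.

Consider the open symmetric convex set
\[
P=\{\gamma\in N^1(X,\RR):L+\gamma\text{ and }L-\gamma\text{ are big}\}.
\]
It contains no nonzero lattice point, since otherwise $L$ would be the midpoint of two big integral classes. By Minkowski's theorem, the Lebesgue measure of $P$ is bounded. But $P$ contains both $U$ and $L/2$, so its measure is at least a fixed positive multiple of the norm of $L$.

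Thus $L$ lies in a fixed finite set of lattice points. The minimal classes are therefore finite modulo $\Bir(X)$, as required. \qed

\begin{thebibliography}{GLSW}

\bibitem[And]{Anderson} M.~T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem[Aut]{Autissier} P.~Autissier, \emph{Un lemme matriciel effectif}, Math. Z. 273 (2013).

\bibitem[Ber]{Berman} R.~Berman, \emph{Bergman kernels and local holomorphic Morse inequalities}, Math. Z. 248 (2004).

\bibitem[BV]{BV} E.~Bombieri and J.~Vaaler, \emph{On Siegel's lemma}, Invent. Math. 73 (1983).

\bibitem[Bos]{Bost} J.-B. Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, S\'eminaire Bourbaki 795, Ast\'erisque 237 (1996).

\bibitem[Dem]{Demailly} J.-P. Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993).

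\bibitem[DS]{DS} S.~Donaldson and S.~Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).

\bibitem[GLSW]{GLSW} C.~Gachet, H.-Y. Lin, I.~Stenger and L.~Wang, \emph{The effective cone conjecture for Calabi--Yau pairs}, arXiv:2406.07307.

\bibitem[GR]{GR} \'E.~Gaudron and G.~R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. 89 (2014).

\bibitem[Kaw]{Kawamata} Y.~Kawamata, \emph{On the cone of divisors of Calabi--Yau fiber spaces}, Internat. J. Math. 8 (1997).

\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Li]{Li} Li, \emph{The Morrison--Kawamata cone conjecture in dimension three}, Hexagon preprint 2612.03531 (2026), as cited in arXiv:2612.44207.

\bibitem[LY]{LY} P.~Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

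\bibitem[LS]{LS} G.~Liu and G.~Sz\'ekelyhidi, \emph{Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below, II}, arXiv:1903.04390.

\bibitem[Loo]{Looijenga} E.~Looijenga, \emph{Discrete automorphism groups of convex cones of finite type}, Compos. Math. 150 (2014).

\bibitem[Lut1]{LutzCone} W.~Lutz, \emph{The Morrison cone conjecture under deformation}, preprint, 2024.

\bibitem[Lut2]{LutzRefl} W.~Lutz, \emph{Reflection groups on smooth projective threefolds}, arXiv:2610.32450.

\bibitem[Mas]{Masser} D.~Masser, \emph{Small values of heights on families of abelian varieties}, Lecture Notes in Math. 1290, Springer, 1987.

\bibitem[Mor]{Morrison} D.~R. Morrison, \emph{Compactifications of moduli spaces inspired by mirror symmetry}, Ast\'erisque 218 (1993).

\bibitem[NC]{NC} \emph{Holomorphic functions, limits and deformation finiteness for noncollapsed K\"ahler manifolds}, arXiv:2612.26793.

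\bibitem[Poo]{Poon} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996).

\bibitem[Ree]{Rees} D.~Rees, \emph{Izumi's theorem}, in: Commutative algebra, MSRI Publ. 15, Springer, 1989.

\bibitem[Ser]{Ser} D.~Serebrennikov, \emph{Constructibility aspects of the cone conjecture}, arXiv:2604.27303.

\bibitem[Sze]{Szendroi} B.~Szendr\H{o}i, \emph{Some finiteness results for Calabi--Yau threefolds}, J. London Math. Soc. 60 (1999).

\bibitem[Tak]{Takayama} S.~Takayama, \emph{On moderate degenerations of polarized Ricci-flat K\"ahler manifolds}, J. Math. Sci. Univ. Tokyo 22 (2015).

\bibitem[Tia]{Tian} G.~Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. 32 (1990).

\bibitem[Tos]{Tosatti} V.~Tosatti, \emph{Families of Calabi--Yau manifolds and canonical singularities}, Int. Math. Res. Not. (2015).

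\bibitem[XuF]{FXu} F.~Xu, \emph{On the cone conjecture and boundedness of rationally connected pairs}, arXiv:2612.18546.

\bibitem[XuK]{KXu} K.~Xu, \emph{Picard ranks and Hodge numbers of Calabi--Yau varieties}, arXiv:2611.30618.

\bibitem[Zel]{Zelditch} S.~Zelditch, \emph{Szeg\H{o} kernels and a theorem of Tian}, Int. Math. Res. Not. (1998).

\bibitem[Zha]{Zhang} S.~Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).

\end{thebibliography}

\end{document}
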